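\documentclass[10pt]{amsart}
\usepackage[a4paper,margin=1.00in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,urlcolor=blue,citecolor=red,linkcolor=blue]{hyperref}

\allowdisplaybreaks[2]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ddt}{\frac{\mathrm d}{\mathrm dt}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\av}[1]{\bigl\langle#1\bigr\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\LL}{\mathcal L}
\newcommand{\ea}{\mathsf a}
\newcommand{\ee}{\mathsf e}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\title[Soliton resolution for a zero-mass equation]{Soliton resolution for radial waves of the zero-mass double-power equation}
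\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study radial finite-energy solutions of
\[
 u_{tt}-\Delta u+\abs{u}^{q-1}u-\abs{u}^{p-1}u=0
 \quad\text{in }\R^n,\qquad n\ge3,\qquad 1<q<p<\frac{n+2}{n-2}.
\]
We prove soliton resolution in continuous time throughout this range, with no smallness, boundedness or spectral assumption. Every global solution is bounded in the energy space, and it splits into one stationary state and outgoing radiation. The stationary state is zero or, up to sign, one of the prescribed-node bound states classified by Chen and Wang. If $q>(n+1)/(n-1)$ and the initial energy has a finite first moment, the radiation is a free wave. The nonlinearity is not a perturbation of the linear equation at spatial infinity, and the proof uses no channel-of-energy estimate. It combines a Morawetz inequality with a moving cutoff, two monotonicity formulas in the radial variable, and a three-radii inequality for time differences. We also treat bounded solutions for a general class of zero-mass nonlinearities.
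\end{abstract}
\maketitle

\section{Introduction and main results}

We consider real radial solutions $u=u(t,r)$, $r=\abs x$, of
\begin{equation}\label{eq:wave}
 u_{tt}-\Delta u=f(u),\qquad x\in\R^n,
\end{equation}
with the zero-mass double-power nonlinearity
\begin{equation}\label{eq:dp}
 f(u)=-\abs{u}^{q-1}u+\abs{u}^{p-1}u,\qquad n\ge3,\qquad 1<q<p<\frac{n+2}{n-2}.
\end{equation}
Let $X$ be the space of radial functions in $\dot H^1\cap L^{q+1}$, let $F(s)=\int_0^sf$, and put
\[
 E(u):=\int\Bigl(\frac{u_t^2+u_r^2}2-F(u)\Bigr)\dd x,\qquad
 N(t):=\int\bigl(u_t^2+u_r^2+\abs u^{q+1}\bigr)\dd x.
\]
A \emph{solution} on $[0,T)$ is a distributional solution with $(u,u_t)\in C([0,T);X\times L^2)$ and constant energy $E$. It is \emph{global} if $T=\infty$. By the local theory of \cite{GV} and finite speed of propagation, radial data in $X\times L^2$ generate a maximal solution, which is global or blows up in finite time. Our proofs use only the definition just given. We write $\mathcal S$ for the set of stationary solutions in $X$. By subcritical elliptic regularity they are of class $C^2$, and they tend to zero at infinity. The question is whether $\mathcal S$ describes the long-time behavior of all global solutions.

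The stationary problem has been studied since Berestycki and Lions \cite{BL}, who conjectured that, for suitable $f$, a radial bound state is determined up to sign by its number of nodes. Uniqueness of ground states is due to Kwong \cite{Kwong} and, for a class containing \eqref{eq:dp}, to Serrin and Tang \cite{ST}. After the partial results \cite{CGY,CLS}, Tang \cite{Tang} proved the conjecture for $f(u)=-u+\abs u^{p-1}u$. Massive double powers are treated in \cite{ChengWang,GJL}. For \eqref{eq:dp}, Chen and Wang obtained the following classification; the case $k=0$ rests on \cite{ST}.

\medskip
\noindent\textbf{Theorem A} (\cite[Theorem~1.1 and Lemma~6.5]{CW})\textbf{.}
\emph{Assume \eqref{eq:dp}. For each integer $k\ge0$, the equation $\Delta u+f(u)=0$ has exactly one radial solution $u_k$ with $u_k(0)>0$, $u_k(\infty)=0$ and exactly $k$ zeros.}
\medskip

A main reason for classifying bound states is the soliton resolution conjecture. For \eqref{eq:wave} it takes the following form.

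\medskip
\noindent\textbf{Soliton resolution conjecture (radial zero-mass case).}
Every global radial solution is asymptotically the sum of one stationary state and a radiation term.
\medskip

Radial soliton resolution is known for the energy-critical wave equation, by Duyckaerts, Kenig and Merle in odd dimensions \cite{DKM13,DKM23} and by \cite{DKMM,CDKM,JL} in the remaining ones. The results closest to ours are those of Jia, Liu and Xu \cite{JLX} for the defocusing quintic equation with a potential in $\R^3$, and of Duyckaerts and Yang \cite{DY} for superquintic equations outside a ball. In all these works the nonlinearity is energy-critical or supercritical at small amplitude, so that a finite-energy solution is almost linear outside a large light cone. For subcritical equations, convergence to equilibria has been proved in the presence of damping \cite{BRS}, or when the nonlinearity is localized in space; see the survey \cite{Komech}. We know of no published resolution theorem for any pair $(p,q)$ in \eqref{eq:dp}.

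The difficulty lies at spatial infinity. Finite energy gives only $f'(u)=O(r^{-2(n-1)(q-1)/(q+3)})$, which is weaker than the critical decay $r^{-2}$. If $q<n/(n-2)$, even the tails of the bound states are nonlinear. If $q\le(n+1)/(n-1)$, the self-interaction of the radiation is of long range \cite{Glassey}. Our main result proves the conjecture in all of these regimes.

\begin{theorem}\label{thm:main}
Assume \eqref{eq:dp}, and let $u$ be a global solution of \eqref{eq:wave}. Then $\sup_{t\ge0}N(t)<\infty$, and there is $Q\in\{0\}\cup\{\pm u_k:k\ge0\}$ such that, as $t\to\infty$,
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\|u(t)-Q\|_{L^{q+1}}+\|u(t)-Q\|_{L^{p+1}}\to0$;
\item $\|(\partial_t+\partial_r)(u-Q)\|_{L^2}+\|\nabla_{t,x}(u-Q)\|_{L^2(\abs{r-t}>\eps t)}\to0$ for every $\eps>0$;
\item $\frac12\|\nabla_{t,x}(u-Q)\|_{L^2}^2\to E(u)-E(Q)$.
\end{enumerate}
If in addition
\begin{equation}\label{eq:short}
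 q>\frac{n+1}{n-1},\qquad \int\abs x\bigl(u_t^2+u_r^2+\abs u^{q+1}\bigr)(0,x)\dd x<\infty,
\end{equation}
then there is a finite-energy solution $u_L$ of the free wave equation such that
\begin{enumerate}[label=\textup{(\roman*)},start=4]
\item $\|\nabla_{t,x}(u-Q-u_L)\|_{L^2}\to0$.
\end{enumerate}
\end{theorem}

Thus $u-Q$ loses all its potential energy, becomes purely outgoing, and travels at speed one. We do not claim (iv) without \eqref{eq:short}. Nonradial data, finite-time blow-up and the massive case $q=1$ are not addressed.

The argument extends to nonlinearities satisfying, with $n,p,q$ as in \eqref{eq:dp} and some $d>0$,
\begin{enumerate}[label=$(f_{\arabic*})$]
\item $f\in C^1(\R)$, $f(0)=0$, and $f'(s)=-q\abs s^{q-1}+O(\abs s^{q-1+d})$ as $s\to0$;
\item $\abs{f(s)}\le C\abs s^p$ for $\abs s\ge1$.
\end{enumerate}

\begin{theorem}\label{thm:general}
Assume $(f_1)$--$(f_2)$, and let $u$ be a global solution with $\sup_{t\ge0}N(t)<\infty$. Every sequence $t_j\to\infty$ has a subsequence along which \textup{(i)--(iii)} hold for some $Q\in\mathcal S$. If $\mathcal S$ is countable, then \textup{(i)--(iii)} hold as $t\to\infty$ for one $Q\in\mathcal S$, and \textup{(iv)} holds under \eqref{eq:short}.
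\end{theorem}

Theorem~A enters only once, to pass from a connected set of equilibria to a single one. Such a passage is not automatic: convergence to a fixed profile can fail for the nonradial quintic equation \cite{CHS}.

The proof has three main ingredients. The first is a Morawetz inequality \cite{Morawetz} with a cutoff that moves outward and then returns. The absorption term bounds its error independently of the size of the solution. It follows that every limit $U$ of time translates of $u$ satisfies the scale-invariant bound $\abs U\le Cr^{-2/(q-1)}$.

Second, we regard $r$ as the evolution variable, as in Kato's proof of the absence of embedded eigenvalues \cite{Kato}. The Emden--Fowler energy, used by V\'eron \cite{Veron} for the elliptic absorption equation, remains monotone for waves after averaging in time. We show that a companion functional is monotone even after division by $r^\beta$ for some $\beta>1$. This gain identifies the leading term of the tail of $U$, uniformly in time.

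Third, time differences of $U$ then solve a wave equation whose potential is asymptotic to an inverse square. A three-radii inequality of Carleman type shows that they vanish.

The auxiliary arguments have earlier sources. The a priori bound uses Levine's virial identity \cite{Levine}, as Cazenave did for the Klein--Gordon equation \cite{Cazenave}. The description of the radiation adapts Shen's inward energy method for defocusing equations \cite{Shen1,Shen2} and the weighted estimate of Dafermos and Rodnianski \cite{DR}.

\begin{corollary}
Under $(f_1)$--$(f_2)$, every radial time-periodic solution of \eqref{eq:wave} is stationary.
\end{corollary}

\begin{proof}
Let $T$ be a period. Theorem~\ref{thm:general} with $t_j=t+jT$ gives $u(t)\in\mathcal S$ for each $t$. Hence $u_{tt}=0$, and periodicity gives $u_t=0$.
\end{proof}

Section~\ref{sec:prelim} contains the multiplier identities and the a priori bounds. Section~\ref{sec:limit} studies the exterior energy and the limit set. Section~\ref{sec:rigidity} proves that the limit set consists of equilibria. Section~\ref{sec:global} describes the radiation and proves the two theorems.

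\section{Preliminaries and multiplier identities}\label{sec:prelim}

We assume $(f_1)$--$(f_2)$ from now on, and normalize the measure so that $\mathrm dx=r^{n-1}\mathrm dr$. Put
\[
 \Phi:=-F,\qquad e:=\tfrac12(u_t^2+u_r^2)+\Phi(u),\qquad
 \gamma:=\frac2{q-1},\qquad \sigma:=2\gamma+2-n,\qquad \vartheta:=\frac{\sigma}{\gamma+1}.
\]
The condition $q<(n+2)/(n-2)$ means that $\sigma>0$. Fix $s_0>0$ such that
\begin{equation}\label{eq:small}
 c\abs s^{q+1}\le\Phi(s)\le C\abs s^{q+1},\qquad s\Phi'(s)\ge\frac{q+3}2\Phi(s),\qquad \abs s\le s_0.
\end{equation}
For all $s$ we have $\Phi(s)\ge c\abs s^{q+1}-C\abs s^{p+1}$. For $\phi\in X$, integration of $\partial_r\abs\phi^{(q+3)/2}$ and H\"older's inequality give
\begin{gather}
 \abs{\phi(R)}^{\frac{q+3}2}\le CR^{1-n}\int_{r>R}\bigl(\phi_r^2+\abs\phi^{q+1}\bigr)\dd x,\label{eq:radial}\\
 R^{-2}\int_{r<R}\phi^2\dd x\le CR^{-\vartheta}\|\phi\|_{L^{q+1}}^2,\qquad
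 \int_{r>R}\frac{\phi^2}{r^2}\dd x\le CR^{-\vartheta}\|\phi\|_{L^{q+1}(r>R)}^2.\label{eq:holder}
\end{gather}
Since $q+1<p+1<2n/(n-2)$, the embedding $X\subset L^{p+1}$ is compact.

\subsection{Multiplier identities}
For weights $h(t,r)$ and $g(t,r)$, the equation gives
\begin{align}
 \ddt\int he\dd x&=\int(h_te-h_ru_tu_r)\dd x,\label{eq:id1}\\
 \ddt\int(hu_r+gu)u_t\dd x&=\int\Bigl[(h_tu_r+g_tu)u_t-g_ruu_r-\frac{h_r}2(u_t^2+u_r^2-2\Phi)\notag\\
 &\qquad+\Bigl(g-\frac{n-1}{2r}h\Bigr)(u_t^2-u_r^2)+\frac{n-1}rh\Phi-gu\Phi'\Bigr]\dd x.\label{eq:id2}
\end{align}
These identities are valid at our regularity. For $r>0$, the function $r^{(n-1)/2}u$ solves a one-dimensional wave equation with locally bounded source. By d'Alembert's formula, $(u_t,u_r)$ is continuous in $r$ with values in $L^2_{\rm loc}(\mathrm dt)$, and all quadratic identities in $t$ or $r$ follow by mollification. Weights that reach the origin occur only in \eqref{eq:id2}. There the part containing $g$ is the weak formulation tested with $gu$. In the part containing $h$ we will have $h=O(r)$, so a cutoff at $r=\rho$ produces an error $O(\int_{r<\rho}(u_t^2+u_r^2+\abs\Phi)\dd x)$, which tends to zero.

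\begin{lemma}\label{lem:speed}
For every $N_0$ there is $R_*\ge1$ with the following property. If $u$ is global and $N(t_0)\le N_0$, then for $t\ge t_0$ we have $\abs u\le s_0$ on $r\ge R_*+t-t_0$, and
\[
 \int_{r>R+t-t_0}e(t)\dd x\le\int_{r>R}e(t_0)\dd x\le CN_0,\qquad R\ge R_*.
\]
\end{lemma}

\begin{proof}
As long as $\abs u\le s_0$ in this region, we have $e\ge\abs{u_tu_r}$ there, and \eqref{eq:id1} gives the energy inequality. If $R_*$ is large, \eqref{eq:small} and \eqref{eq:radial} then give $\abs u\le s_0/2$. A continuity argument concludes the proof.
\end{proof}

\subsection{Control of global solutions}
Call a global solution \emph{controlled} if
\begin{enumerate}[label=\textup{(C\arabic*)}]
\item for some $N_0\ge N(0)$ and $T_0>0$, every interval of length $T_0$ in $[0,\infty)$ contains a time with $N(t)\le N_0$;
\item for every $\rho>0$ there is $T$ such that $u$ is bounded and uniformly continuous on $[T,\infty)\times[\rho,\infty)$.
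\end{enumerate}
By Lemma~\ref{lem:speed}, (C1) alone provides $R_0\ge1$ such that
\begin{equation}\label{eq:ext}
 \abs{u(t,r)}\le s_0\quad\text{for }t\ge0,\ r\ge R_0,\qquad \sup_{t\ge0}\int_{r>R_0}e\dd x<\infty.
\end{equation}
A function of two variables that is bounded in $H^1$ in one variable, and Lipschitz in the other with values in $L^2$, is H\"older continuous. Hence \eqref{eq:ext} gives (C2) for $\rho=R_0$. For the same reason, every global solution with $\sup N<\infty$ is controlled.

\begin{proposition}\label{prop:control}
Under \eqref{eq:dp}, every global solution is controlled.
\end{proposition}

\begin{proof}
\textbf{Step 1: recurrence of bounded states.}
Suppose $N(t_0)\le N_0$, and let $R=R_*$. On $[t_0,t_0+R]$ we have $\abs u\le s_0$ for $r\ge2R$. Let $0\le\chi(r)\le1$ be a standard cutoff, equal to $1$ for $r\le2R$ and to $0$ for $r\ge3R$, and put $y=\frac12\int\chi u^2\dd x$. Since $uf(u)=(p+1)F(u)+\frac{p-q}{q+1}\abs u^{q+1}$, identity \eqref{eq:id2} with $h=0$ and $g=\chi$ gives
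\begin{align*}
 y''&=\int\chi\Bigl(\frac{p+3}2u_t^2+\frac{p-1}2u_r^2+\frac{p-q}{q+1}\abs u^{q+1}\Bigr)\dd x
 +(p+1)\Bigl(\int(1-\chi)e\dd x-E\Bigr)+\frac12\int u^2\Delta\chi\dd x\\
 &\ge cN-(p+1)E-CN^{\frac2{q+1}}.
\end{align*}
Here we used \eqref{eq:small}, \eqref{eq:holder} and $R\ge1$. Also $y\le CR^2N^{2/(q+1)}$. The constants depend only on $n,p,q$.

Take $\eta_0\in C_c^\infty(0,1)$ with $0\le\eta_0\le1$ and $\eta_0=1$ on $[\frac13,\frac23]$, and put $\eta(t)=\eta_0((t-t_0)/R)^{2\gamma+2}$. Then $\abs{\eta''}\le CR^{-2}\eta^{2/(q+1)}$. Multiplying by $\eta$ and integrating by parts, we obtain
\[
 \int\eta N\dd t\le CR\abs E+C\int_{t_0}^{t_0+R}(\eta N)^{\frac2{q+1}}\dd t.
\]
By Young's inequality, $N(t_1)\le C_0(1+\abs E)$ for some $t_1\in[t_0+R/3,t_0+2R/3]$, with $C_0$ independent of $N_0$. Choosing $N_0=\max\{N(0),C_0(1+\abs E)\}$ and iterating proves (C1), and hence \eqref{eq:ext}.

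\step{Step 2: propagation toward the origin.}
Put $S=\frac12(u_t^2+u_r^2)+F(u)-\min F$. Then $S\ge\abs{u_tu_r}$ and
\[
 \partial_rS=\partial_t(u_tu_r)-\frac{n-1}ru_r^2\ge\partial_t(u_tu_r)-\frac{2(n-1)}rS.
\]
Hence, for $t_0>2R_0+1$, the function $r^{2(n-1)}\int_{\abs{t-t_0}\le r+1}S\dd t$ is nondecreasing on $(0,2R_0]$. By \eqref{eq:ext}, its mean over $[R_0,2R_0]$ is bounded independently of $t_0$. Therefore $\int_{\abs{t-t_0}\le1}S\dd t\le Cr^{-2(n-1)}$ for $r\le R_0$. Since $F(s)\to\infty$ as $\abs s\to\infty$, this proves (C2).
\end{proof}

For the rest of the paper $u$ is a controlled solution with energy $E$, and constants may depend on $u$.

\section{Exterior energy and the limit set}\label{sec:limit}

\subsection{A Morawetz inequality with a moving cutoff}
Put $m=2\gamma+2$. Choose a smooth $\zeta\ge0$ supported in $[1,2]$ with $\int\zeta^m=1$, and let $H(y)=\int_0^y\zeta^m$. Fix $\theta\in(\frac4{q+3},1)$. For $\rho\ge R_0$ and a constant $k_0>0$, define
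\[
 h=H(r/\rho),\qquad g=\frac{n-1}{2r}h+\frac\theta2h_r,\qquad
 I_\pm(t,\rho):=\int\bigl[(hu_r+gu)u_t\pm k_0he\bigr]\dd x.
\]
By \eqref{eq:holder} and \eqref{eq:ext}, $I_\pm$ is bounded.

\begin{lemma}\label{lem:morawetz}
There are $k_0,\eps_0>0$ such that, for every piecewise linear $\rho(t)\ge R_0$ with $\abs{\rho'}\le\eps_0$,
\[
 \ddt I_\pm(t,\rho(t))+c\int\frac hr\Phi(u)\dd x\le C\rho(t)^{-1-\sigma}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:id1} and \eqref{eq:id2}, the derivative of $I_\pm$ is the integral of
\begin{multline*}
 -\frac{h_r}2\bigl[(1-\theta)u_t^2+(1+\theta)u_r^2+\theta u\Phi'-2\Phi\bigr]-\frac{n-1}{2r}h(u\Phi'-2\Phi)\\
 +h_tu_tu_r\pm k_0(h_te-h_ru_tu_r)+g_tuu_t+\tfrac12u^2\Delta g.
\end{multline*}
By \eqref{eq:small} and the choice of $\theta$, the first line is at most $-c(h_re+h\Phi/r)$. With $\zeta$ evaluated at $r/\rho$, and because $\Delta(1/r)\le0$, we have
\[
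 h_r=\rho^{-1}\zeta^m,\qquad \abs{h_t}\le2\eps_0h_r,\qquad
 \abs{g_t}\le C\eps_0\rho^{-2}\zeta^{m-1},\qquad \Delta g\le C\rho^{-3}\zeta^{m-2}.
\]
So the second line is at most $C(k_0+\eps_0)h_re+C\rho^{-3}\zeta^{m-2}u^2$. Since $(m-2)/m=2/(q+1)$, Young's inequality gives, for each $\eta>0$,
\[
 \rho^{-3}\zeta^{m-2}u^2\le\eta h_r\abs u^{q+1}+C_\eta\rho^{-2\gamma-3}\mathbf 1_{\{\rho\le r\le2\rho\}}.
\]
The last term has integral $C\rho^{-1-\sigma}$. It remains to take $k_0,\eps_0,\eta$ small.
\end{proof}

\begin{proposition}\label{prop:ell}
There is $\ell\ge0$ such that, for $R\ge R_0$ and $0<\eps\le\eps_0/2$,
\begin{gather}
 \limsup_{t\to\infty}\Bigl|\int H\Bigl(\frac rR\Bigr)e\dd x-\ell\Bigr|\le CR^{-\sigma},\qquad
 \lim_{t\to\infty}\int H\Bigl(\frac r{\eps t}\Bigr)e\dd x=\ell,\label{eq:ell}\\
 \limsup_{t\to\infty}\int_{2R<r<\eps t}e\dd x\le CR^{-\sigma},\label{eq:gap}\\
 \int_{R_0/\eps}^\infty\int_{r>2\eps t}\frac{\Phi(u)}r\dd x\dd t<\infty.\label{eq:mor}
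\end{gather}
\end{proposition}

\begin{proof}
Let $R,R'\ge R_0$ and $\abs{R-R'}\le\eps_0(t'-t)$. Apply Lemma~\ref{lem:morawetz} on $[t,t']$ with
\[
 \rho(s)=\min\{R+\eps_0(s-t),\ R'+\eps_0(t'-s)\}.
\]
The integral of $\rho^{-1-\sigma}$ is bounded independently of $t'-t$, and we obtain
\begin{equation}\label{eq:almost}
 I_\pm(t',R')\le I_\pm(t,R)+C(R^{-\sigma}+R'^{-\sigma}).
\end{equation}
Hence $\limsup_tI_\pm(t,R')\le\liminf_tI_\pm(t,R)+C(R^{-\sigma}+R'^{-\sigma})$ for all $R,R'\ge R_0$. It follows that there are numbers $\ell_\pm$ with $\limsup_t\abs{I_\pm(t,R)-\ell_\pm}\le CR^{-\sigma}$.

In \eqref{eq:almost}, take $R'=\eps t'$ and let $t'\to\infty$, then $t\to\infty$, then $R\to\infty$. This gives $\limsup_tI_\pm(t,\eps t)\le\ell_\pm$. Taking instead $R=\eps t$ and letting $t'\to\infty$, then $R'\to\infty$, gives $I_\pm(t,\eps t)\ge\ell_\pm-C(\eps t)^{-\sigma}$. Since $I_+-I_-=2k_0\int he\dd x$, we obtain \eqref{eq:ell} with $\ell=(\ell_+-\ell_-)/(2k_0)$. Subtracting the two statements in \eqref{eq:ell} gives \eqref{eq:gap}. Finally, \eqref{eq:mor} is Lemma~\ref{lem:morawetz} with $\rho=\eps t$.
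\end{proof}

\subsection{The limit set}
Let $\Omega$ be the set of locally uniform limits in $\R\times(0,\infty)$ of sequences $u(t_j+\cdot,\cdot)$ with $t_j\to\infty$. By (C2), $\Omega$ is the $\omega$-limit set of a continuous precompact trajectory in a metric space. It is therefore nonempty, compact, connected, and invariant under time translations. Each $U\in\Omega$ solves \eqref{eq:wave} for $r>0$. Put $R_1=2R_0$. By \eqref{eq:gap}, weak lower semicontinuity and \eqref{eq:radial},
\begin{equation}\label{eq:tail}
 \operatorname*{ess\,sup}_{t\in\R}\int_{r>R}\bigl(U_t^2+U_r^2+\abs U^{q+1}\bigr)\dd x\le CR^{-\sigma},\qquad
 \sup_{t\in\R}\abs{U(t,R)}\le CR^{-\gamma},\qquad R\ge R_1.
\end{equation}

\begin{lemma}\label{lem:uc}
If $U^1,U^2\in\Omega\cup\{0\}$ agree on $\R\times[R,\infty)$ for some $R$, then $U^1=U^2$.
\end{lemma}

\begin{proof}
The function $z=r^{(n-1)/2}(U^1-U^2)$ is bounded on $\R\times[\rho,R]$ and satisfies $\abs{z_{rr}-z_{tt}}\le C_\rho\abs z$ there. D'Alembert's formula in the variable $r$ gives $\sup_t\abs{z(t,r)}\le C\int_r^R\sup_t\abs{z(t,r')}\dd r'$. By Gronwall's lemma, $z=0$.
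\end{proof}

\subsection{Stationary limits}
Write $\chi_R=1-H(r/R)$.

\begin{proposition}\label{prop:stat}
Suppose that $u(t_j+\cdot,\cdot)\to Q\in\Omega$ with $t_j\to\infty$, and that $Q$ is independent of $t$. Then $Q\in\mathcal S$, $E(Q)=E-\ell$, the sequence $N(t_j)$ is bounded, and
\[
 \|u(t_j)-Q\|_{L^{p+1}}+\|\nabla_{t,x}(u-Q)(t_j)\|_{L^2(r<R)}\to0\qquad\text{for every }R.
\]
\end{proposition}

\begin{proof}
\textbf{Step 1: boundedness.}
By (C1), there are $t_j'\in[t_j-T_0,t_j]$ with $N(t'_j)\le N_0$. Hence $Q\in X$. Conservation of energy gives $N(t)\le C_1(\abs E+\|u(t)\|_{L^{p+1}}^{p+1})$. Put
\[
 N_1=1+N_0+C_1\bigl(\abs E+\|Q\|_{L^{p+1}}^{p+1}\bigr),
\]
and fix $T>0$. Suppose that $N(s_j)=N_1$ for some $s_j\in[t_j',t_j+T]$ and infinitely many $j$. By compactness $u(s_j)\to Q$ in $L^{p+1}$, so $\limsup N(s_j)\le N_1-1$, a contradiction. As $N$ is continuous, $N<N_1$ on $[t_j,t_j+T]$ for large $j$. Consequently $u(t_j+t)\to Q$ in $L^{p+1}$ uniformly for $t\in[0,T]$. In particular $Q$ solves the equation across the origin, and $Q\in\mathcal S$.

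\step{Step 2: the energy of the limit.}
Put $\Gamma(s)=(n+1)\Phi(s)-\frac{n-1}2s\Phi'(s)$. For $R\ge R_1$, identity \eqref{eq:id2} with $h=r\chi_R$ and $g=\frac{n-1}2\chi_R$ gives
\[
 \ddt\int\chi_R\Bigl(ru_r+\frac{n-1}2u\Bigr)u_t\dd x=\int\chi_R\bigl(\Gamma(u)-e\bigr)\dd x+O\Bigl(\int_{R<r<2R}\Bigl(e+\frac{u^2}{r^2}\Bigr)\dd x\Bigr).
\]
For large $t$, the error is $O(R^{-\sigma})$ by \eqref{eq:gap} and Young's inequality, and \eqref{eq:ell} gives
\begin{equation}\label{eq:core}
 \int\chi_Re\dd x=E-\ell+O(R^{-\sigma}).
\end{equation}
Average over $[t_j,t_j+T]$ and let $j\to\infty$, then $T\to\infty$, then $R\to\infty$. By Step~1 we obtain $E-\ell=\int\Gamma(Q)\dd x$. The same identity, applied to $Q$, gives $E(Q)=\int\Gamma(Q)\dd x$. Hence $E(Q)=E-\ell$.

\step{Step 3: strong convergence.}
By \eqref{eq:core}, \eqref{eq:tail} and the convergence in $L^{p+1}$,
\[
 \limsup_{j\to\infty}\int\chi_R(u_t^2+u_r^2)(t_j)\dd x\le\int\chi_RQ_r^2\dd x+CR^{-\sigma}.
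\]
Since $u_r(t_j)\rightharpoonup Q_r$ in $L^2$, this gives $\limsup_j\int\chi_R\abs{\nabla_{t,x}(u-Q)(t_j)}^2\dd x\le CR^{-\sigma}$. Letting $R\to\infty$ completes the proof.
\end{proof}

\begin{lemma}\label{lem:zero}
If $0\in\Omega$, then $\Omega=\{0\}$.
\end{lemma}

\begin{proof}
Put $Y_R(t)=\int\chi_R(u_t^2+u_r^2+\abs u^{q+1})\dd x$ for $R\ge R_0$. By \eqref{eq:ext} and Sobolev's inequality on the ball of radius $R_0$, whenever $Y_R\le1$ we have
\[
 \int\chi_Re\dd x\ge cY_R-C\int_{r<R_0}\abs u^{p+1}\dd x\ge cY_R-CY_R^{\frac{p+1}{q+1}},
\]
with constants independent of $R$. So there is $y_0>0$ such that $Y_R\le y_0$ implies $Y_R\le C\int\chi_Re\dd x$. By Proposition~\ref{prop:stat}, $E=\ell$ and $Y_R(t_j)\to0$ along a sequence $t_j\to\infty$. For large $R$, \eqref{eq:core} and the continuity of $Y_R$ give $Y_R(t)\le CR^{-\sigma}<y_0$ for all large $t$. Hence $u(t)\to0$ in $L^{q+1}_{\rm loc}$.
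\end{proof}

\section{Algebraic tails and rigidity}\label{sec:rigidity}

The aim of this section is the following result.

\begin{theorem}\label{thm:rigid}
Every $U\in\Omega$ is independent of $t$.
\end{theorem}

By Lemma~\ref{lem:zero}, we may assume throughout the section that $0\notin\Omega$. We fix $U\in\Omega$ and work in $r\ge R_1$.

\subsection{Estimates in the radial direction}
Put
\[
 D=r\partial_r,\qquad \LL_a=D^2-aD-r^2\partial_t^2,\qquad K[\xi]=\tfrac12r^2(\xi_t^2+\xi_r^2).
\]
For every real $\nu$,
\begin{equation}\label{eq:conj}
 r^{\nu+2}(\Delta-\partial_t^2)\phi=\LL_{2\nu+2-n}(r^\nu\phi)+\nu(\nu+2-n)r^\nu\phi.
\end{equation}
The functions $\xi$ below are weighted multiples of $U$ or of its time differences, so they have the regularity described in Section~\ref{sec:prelim}. Define
\[
 \|\xi\|_{t_0,r}^2=\frac1r\int_{\abs{t-t_0}\le r}\bigl(\xi^2+K[\xi]\bigr)(t,r)\dd t,\qquad
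 \|\xi\|_r=\sup_{t_0}\|\xi\|_{t_0,r},\qquad
 [\xi]_r^2=\sup_{t_0}\frac1r\int_{\abs{t-t_0}\le r}\xi^2\dd t.
\]
By Sobolev's inequality, $\abs{\xi(t,r)}\le C\|\xi\|_{t_0,r}$ for $\abs{t-t_0}\le r$.

\begin{lemma}\label{lem:back}
Let $a\ge1$, and suppose that $\abs{\LL_a\xi}\le A\abs\xi$ in $\{r_1\le r\le r_2,\ \abs{t-t_0}\le r\}$. Then, with an absolute constant $C$,
\[
 \|\xi\|_{t_0,r_1}\le C(r_2/r_1)^{CA}\|\xi\|_{t_0,r_2}.
\]
\end{lemma}

\begin{proof}
Take $t_0=0$ and put $J(r)^2=\int_{-r}^r(\xi_t^2+\xi_r^2)\dd t$. We have
\[
 \partial_r(\xi_t^2+\xi_r^2)=2\partial_t(\xi_t\xi_r)+\frac{2(a-1)}r\xi_r^2+\frac2{r^2}\xi_r\LL_a\xi.
\]
The boundary terms at $t=\pm r$ in the derivative of $J^2$ are $(\xi_t\pm\xi_r)^2\ge0$. Hence
\[
 J(r)\le J(r_2)+A\int_r^{r_2}\rho^{-3/2}\|\xi\|_{0,\rho}\dd\rho.
\]
The mean $\bar\xi(r)=\frac12\int_{-1}^1\xi(ry,r)\dd y$ satisfies $\abs{\bar\xi'}\le r^{-1/2}J$, and $\|\xi\|_{0,r}\le C(\abs{\bar\xi}+r^{1/2}J)$ by Poincar\'e's inequality. Integrating from $r_2$ and using Fubini's theorem, we obtain
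\[
 \|\xi\|_{0,r}\le C\|\xi\|_{0,r_2}+CA\int_r^{r_2}\|\xi\|_{0,\rho}\frac{\mathrm d\rho}\rho.
\]
Gronwall's lemma gives the claim.
\end{proof}

In particular, if $\abs{\LL_a\xi}\le C\abs\xi$ and $a\ge1$, then
\begin{equation}\label{eq:meanvalue}
 \|\xi\|_{t_0,r}^2\le C\int_r^{2r}\|\xi\|_{t_0,\rho}^2\frac{\mathrm d\rho}\rho.
\end{equation}

For $t_0\in\R$ and $L>0$, define the time average
\[
 \av{Z}(r)=\frac1{2L}\int_\R\exp\Bigl(-\frac{\abs{t-t_0}}L\Bigr)Z(t,r)\dd t.
\]
All constants below are independent of $t_0$ and $L$. For $r\le L$,
\begin{equation}\label{eq:compare}
 \frac r{CL}\|\xi\|_{t_0,r}^2\le\av{\xi^2+K[\xi]}\le C\|\xi\|_r^2,\qquad \av{\xi^2}\le C[\xi]_r^2.
\end{equation}
Let $\mu\in[0,1]$ be constant, and allow $a$ to depend on $r$. Multiplying $\LL_a\xi$ by $D\xi+\mu\xi$ and using $\abs{\langle Z_t\rangle}\le\langle\abs Z\rangle/L$, we find
\begin{multline}\label{eq:side}
 D\av{K[\xi]+\mu\xi D\xi-\tfrac12\mu a\xi^2}
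 =\av{(a+\mu)(D\xi)^2+(1-\mu)r^2\xi_t^2+(D\xi+\mu\xi)\LL_a\xi-\tfrac12\mu(Da)\xi^2}\\
 +O(r/L)\av{K[\xi]+\mu\xi^2}.
\end{multline}

\subsection{The leading term of the tail}
Put
\[
 w=r^\gamma U,\qquad \lambda=\gamma(\gamma+2-n)=\frac{\sigma^2-(n-2)^2}4,\qquad c_*=\max\{\lambda,0\}^{\frac1{q-1}},
\]
and let $W(s)=\frac1{q+1}\abs s^{q+1}-\frac\lambda2s^2+\text{const}$, normalized by $\min W=0$. The minimum is attained at $\pm c_*$, and the critical points of $W$ are $0$ and $\pm c_*$. By \eqref{eq:tail}, $w$ is bounded. By \eqref{eq:conj} and $(f_1)$,
\begin{equation}\label{eq:w}
 \LL_\sigma w=W'(w)+O(r^{-\gamma d}),\qquad
 \abs{\LL_{n-2}(r^{n-2}U)}\le C\abs w^{q-1}\abs{r^{n-2}U}.
\end{equation}
Thus \eqref{eq:meanvalue} applies to $r^{n-2}U$, and therefore to $w$. Together with \eqref{eq:tail}, it gives
\begin{equation}\label{eq:wbound}
 \sup_{r\ge R_1}\|w\|_r<\infty.
\end{equation}
We measure the oscillation of $w$ by
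\[
 \Theta(t,r)=r^{-2}\int_r^{2r}\int_{\abs{t'-t}\le4r}K[w](t',\rho)\dd t'\dd\rho.
\]

\begin{lemma}\label{lem:box}
For every $\eta>0$ there are $C_\eta,R_\eta$ such that
\[
 \bigl|\abs{w(t,r)}-c_*\bigr|\le\eta+C_\eta\Theta(t,r),\qquad t\in\R,\quad r\ge R_\eta.
\]
\end{lemma}

\begin{proof}
Since $w$ is bounded, it suffices to show that $r_j\to\infty$ and $\Theta(t_j,r_j)\to0$ imply $\abs{w(t_j,r_j)}\to c_*$. By \eqref{eq:wbound}, the functions $w(t_j+r_jt,r_jr)$ are equicontinuous on $[-4,4]\times[1,2]$. Their gradients tend to zero in $L^2$. So a subsequence converges uniformly to a constant $s$, and $W'(s)=0$ by \eqref{eq:w}. It remains to exclude $s=0$ when $c_*>0$, that is, when $\alpha:=\gamma+2-n>0$.

In that case, \eqref{eq:meanvalue} gives
\[
 \delta_j:=\sup_{\abs{t_0-t_j}\le r_j}\|w\|_{t_0,r_j}\to0.
\]
Fix a small $\delta_0>0$. Let $j$ be large and $\abs{t_0-t_j}\le r_j$. As long as $\abs w\le\delta_0$ in $\{r\le\rho\le r_j,\ \abs{t-t_0}\le\rho\}$, we may apply Lemma~\ref{lem:back} to $r^{n-2}U=r^{-\alpha}w$ with $A=C\delta_0^{q-1}$. This gives
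\[
 \|w\|_{t_0,r}\le C\delta_j(r/r_j)^{\alpha/2}.
\]
This bound improves the assumption $\abs w\le\delta_0$, so by continuity it holds for all $r\in[R_1,r_j]$. Thus $U(t_j+t,r)\to0$ for every $t\in\R$ and $r\ge R_1$. Since $\Omega$ is compact and translation invariant, it contains an element that vanishes for $r\ge R_1$. Lemma~\ref{lem:uc} gives $0\in\Omega$, contrary to our assumption.
\end{proof}

\begin{proposition}\label{prop:leading}
As $r\to\infty$, $w(t,r)$ converges uniformly in $t$ to one of the constants $\pm c_*$.
\end{proposition}

\begin{proof}
Put
\[
 \mu=\tfrac12\max\{1-\sigma,0\},\qquad \beta=1+\tfrac12\min\{\sigma,1\}>1,
\]
and
\[
 \mathcal F=\av{K[w]+\mu wDw-\tfrac12\mu\sigma w^2-W(w)},\qquad
 \mathcal J=\mathcal F+\tfrac12\mu\beta\av{w^2}\ge\mathcal F.
\]
Both are bounded for $R_1\le r\le L$, by \eqref{eq:compare} and \eqref{eq:wbound}. If $\mu>0$, then $\sigma<1\le n-2$, so that
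\begin{equation}\label{eq:lambda}
 -\lambda\ge\tfrac14(1-\sigma^2)>0,\qquad c_*=0,\qquad sW'(s)\ge-\lambda s^2,\qquad W(s)\ge-\tfrac12\lambda s^2.
\end{equation}

\step{Step 1: two monotonicity formulas.}
Identities \eqref{eq:side} and \eqref{eq:w} give
\begin{align*}
 D\mathcal F&=\av{(\sigma+\mu)(Dw)^2+(1-\mu)r^2w_t^2+\mu wW'(w)}+\mathcal E,\\
 D\mathcal J-\beta\mathcal J&=\av{(\sigma+\mu-\tfrac\beta2)(Dw)^2+(1-\mu-\tfrac\beta2)r^2w_t^2}\\
 &\qquad+\av{\mu wW'(w)+\beta W(w)-\tfrac12\mu\beta(\beta-\sigma)w^2}+\mathcal E,
\end{align*}
where $\abs{\mathcal E}\le C(r/L)\langle K[w]+\mu w^2\rangle+Cr^{-\gamma d}$.

If $\sigma\ge1$, then $\mu=0$ and $\beta=3/2$. The two derivative coefficients in the second formula are then at least $1/4$, and $W\ge0$. If $\sigma<1$, both coefficients equal $\sigma/4$. By \eqref{eq:lambda}, the remaining terms are then at least $w^2$ times
\[
 \frac{1-\sigma^2}4\Bigl(1-\frac\sigma4\Bigr)-\frac{1-\sigma}4\Bigl(1-\frac{\sigma^2}4\Bigr)=\frac{3\sigma(1-\sigma)}{16}>0.
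\]
Hence there is $c_0\in(0,1)$ such that, for $R_1\le r\le c_0L$,
\begin{equation}\label{eq:mono}
 D\mathcal F\ge c\av{K[w]}-Cr^{-\gamma d},\qquad D(r^{-\beta}\mathcal J)\ge-Cr^{-\beta-\gamma d}.
\end{equation}
Integrating up to $c_0L$, we obtain
\begin{equation}\label{eq:upper}
 \int_{R_1}^{c_0L}\av{K[w]}\frac{\mathrm dr}r\le C,\qquad
 \mathcal F(r)\le C(r/L)^\beta+Cr^{-\gamma d}\quad(R_1\le r\le c_0L).
\end{equation}

\step{Step 2: a lower bound at a smaller radius.}
Fix $M\ge2/c_0$, let $r$ be large, and take $L=Mr$. By the first bound in \eqref{eq:upper}, there is $\rho\in[\sqrt r,r]$ such that
\[
 \av\Theta(\rho)\le C\int_\rho^{2\rho}\av{K[w]}\frac{\mathrm d\rho'}{\rho'}\le\frac C{\log r}.
\]
Since $w$ is bounded, and $c_*=0$ whenever $\mu>0$, we have $\mathcal F\ge-C\av{\abs{\abs w-c_*}}$. Lemma~\ref{lem:box} therefore gives $\mathcal F(\rho)\ge-o(1)$ as $r\to\infty$, uniformly in $t_0$.

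\step{Step 3: decay of the oscillation.}
By \eqref{eq:mono}, \eqref{eq:upper} and Step~2,
\[
 \Theta(t_0,r)\le CM\int_r^{2r}\av{K[w]}\frac{\mathrm d\rho'}{\rho'}
 \le CM\bigl(\mathcal F(2r)-\mathcal F(\rho)+o(1)\bigr)\le CM^{1-\beta}+o(1),
\]
uniformly in $t_0$, with $C$ independent of $M$. Since $\beta>1$ and $M$ is arbitrary, $\sup_t\Theta(t,r)\to0$. By Lemma~\ref{lem:box}, $\abs w\to c_*$ uniformly in $t$. If $c_*>0$, the continuous function $w$ has constant sign for large $r$.
\end{proof}

\subsection{Time differences}

\begin{lemma}\label{lem:three}
Let $a\ge1$ and $0<\delta<1/2$. There are $\eps_1,C>0$ with the following property. Suppose that $\abs{\LL_a\xi}\le\eps_1\abs\xi$ for $r\ge R$, and that $\|\xi\|_r$ is locally bounded. Then, for $R\le r_1\le r_2$ and $M\ge2$,
\begin{equation}\label{eq:three}
 \|\xi\|_{r_2}^2\le CM(r_2/r_1)^\delta[\xi]_{r_1}^2+CM^{\delta-a}\|\xi\|_{Mr_2}^2.
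\end{equation}
\end{lemma}

\begin{proof}
Define
\[
 b(r)=\min\Bigl\{\frac\delta2+\eps_1\max\Bigl\{\log\frac r{r_2},0\Bigr\},\ \frac{a+1-\delta}2\Bigr\},\qquad
 \varphi(r)=\int_{r_2}^rb(\rho)\frac{\mathrm d\rho}\rho,\qquad z=\exp(-\varphi)\xi.
\]
Since $\abs{Db}\le\eps_1$, we have $\LL_{a-2b}z=b(a-b)z+O(\eps_1)\abs z$. Put $\mu=1-\delta/2$ and
\[
 \mathcal G=\av{K[z]+\mu zDz-\tfrac12\mu(a-2b)z^2-\tfrac12b(a-b)z^2}.
\]
By \eqref{eq:side},
\[
 D\mathcal G=\av{(a-2b+\mu)(Dz)^2+(1-\mu)r^2z_t^2+\mu b(a-b)z^2}+O(\eps_1+r/L)\av{z^2+K[z]}.
\]
Each of $a-2b+\mu$, $1-\mu$, $b$ and $a-b$ is at least $\delta/2$. Fix $\eps_1$ and $c_1$ small, and take $L=Mr_2/c_1$. Then $D\mathcal G\ge c\langle z^2+K[z]\rangle$ on $[r_1,Mr_2]$. Moreover
\[
 -C\av{z^2}\le\mathcal G\le C\av{z^2+K[z]}.
\]
The factor $\exp(-2\varphi)$ equals $(r_2/r_1)^\delta$ at $r_1$, is comparable to $1$ on $[r_2,2r_2]$, and is at most $CM^{\delta-a-1}$ at $Mr_2$. Integrating over $[r_1,Mr_2]$ and using \eqref{eq:compare}, we obtain
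\[
 \int_{r_2}^{2r_2}\av{\xi^2+K[\xi]}\frac{\mathrm dr}r\le C(r_2/r_1)^\delta[\xi]_{r_1}^2+CM^{\delta-a-1}\|\xi\|_{Mr_2}^2.
\]
By \eqref{eq:meanvalue} and \eqref{eq:compare}, the left side is at least $\|\xi\|_{t_0,r_2}^2/(CM)$. Taking the supremum over $t_0$ proves \eqref{eq:three}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
For $s>0$, put $\phi=U(\cdot+s,\cdot)-U$. Then $(\Delta-\partial_t^2)\phi=V\phi$, where $V=-\int_0^1f'(U+y\phi)\dd y$. By $(f_1)$ and Proposition~\ref{prop:leading}, $r^2V\to qc_*^{q-1}$ as $r\to\infty$, uniformly in $t$ and $s$. Define $\nu\ge n-2$ by $\nu(\nu+2-n)=qc_*^{q-1}$, and put
\[
 \xi=r^\nu\phi,\qquad a=2\nu+2-n\ge1,\qquad \delta=\tfrac13\min\{1,\sigma\}.
\]
By \eqref{eq:conj}, $\LL_a\xi=(r^2V-qc_*^{q-1})\xi$. Hence there is $R$, independent of $s$, such that on $r\ge R$ Lemma~\ref{lem:three} applies, and Lemma~\ref{lem:back} applies with $CA\le1/2$. By \eqref{eq:wbound},
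\begin{equation}\label{eq:rough}
 \|\xi\|_r^2\le Cr^{2\nu-2\gamma}=Cr^{a-\sigma}.
\end{equation}
Fix $M$ so large that the constant in \eqref{eq:three} satisfies $CM^{2\delta-a}\le1/2$ and $CM^{\delta-\sigma}\le1/2$. For any $\alpha\le\delta$ and $B>0$, iteration and \eqref{eq:rough} give the implication
\begin{equation}\label{eq:iterate}
 \|\xi\|_r^2\le Br^\alpha+CM^{\delta-a}\|\xi\|_{Mr}^2\ \text{ for all }r\ge R
 \quad\Longrightarrow\quad \|\xi\|_r^2\le2Br^\alpha\ \text{ for all }r\ge R.
\end{equation}

\step{Step 1: a bound uniform in the shift.}
Apply \eqref{eq:three} with $r_1=R$ and $r_2=r$. Since $[\xi]_R$ is bounded independently of $s$, \eqref{eq:iterate} gives $\|\xi\|_r^2\le Cr^\delta$ uniformly in $s$.

\step{Step 2: gain of one power of $r$.}
By Step~1,
\[
 [U_t(\cdot+s,\cdot)-U_t]_r^2\le Cr^{\delta-2\nu-2}\qquad\text{for all }s>0.
\]
Since $U$ is bounded, the mean of $U_t(t+s,r)$ over $0\le s\le S$ tends to zero uniformly as $S\to\infty$. Minkowski's inequality therefore gives $[U_t]_r^2\le Cr^{\delta-2\nu-2}$. Writing $\phi$ as an integral of translates of $U_t$, we obtain
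\[
 [\xi]_r^2\le s^2r^{2\nu}[U_t]_r^2\le Cs^2r^{\delta-2}.
\]

\step{Step 3: vanishing.}
Fix $s$, and apply \eqref{eq:three} with $r_1=r_2=r$. Step~2 and \eqref{eq:iterate} give $\|\xi\|_r^2\le Cs^2r^{\delta-2}$. For $R\le r\le r'$, Lemma~\ref{lem:back} yields
\[
 \|\xi\|_r\le C(r'/r)^{1/2}\|\xi\|_{r'}\le Cs\,(r')^{(\delta-1)/2}.
\]
Letting $r'\to\infty$, we find $U(\cdot+s,\cdot)=U$ for $r\ge R$. By Lemma~\ref{lem:uc}, this holds for all $r>0$.
\end{proof}

\section{Radiation and global resolution}\label{sec:global}

For $r\ge R_0$, put $v=r^{(n-1)/2}u$. Then $v_{tt}-v_{rr}+P_v=0$, where
\[
 P(r,v)=\frac{(n-1)(n-3)}{8r^2}v^2+r^{n-1}\Phi\bigl(r^{-\frac{n-1}2}v\bigr)\ge0.
\]
The partial derivative $P_r$, taken at fixed $v$, satisfies
\begin{equation}\label{eq:Pr}
 rP_r=-\frac{(n-1)(n-3)}{4r^2}v^2-\frac{n-1}2r^{n-1}(u\Phi'-2\Phi)\le0.
\end{equation}
Define the total and incoming densities
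\[
 \ee=\tfrac12(v_t^2+v_r^2)+P,\qquad \ea=\tfrac12(v_t+v_r)^2+P.
\]
By \eqref{eq:holder} and \eqref{eq:ext}, they differ from $r^{n-1}e$ and $r^{n-1}(e+u_tu_r)$, respectively, by $O(\rho^{-\vartheta/2})$ in $L^1((\rho,\infty),\mathrm dr)$. For weights $h$ supported in $r\ge R_0$,
\begin{align}
 \ddt\int h\ea\dd r&=\int\bigl[\tfrac12(h_t-h_r)(v_t+v_r)^2+(h_t+h_r)P+hP_r\bigr]\dd r,\label{eq:ida}\\
 \ddt\int h\ee\dd r&=\int\bigl[(h_t+h_r)\ee-h_r\ea\bigr]\dd r.\label{eq:ide}
\end{align}

\subsection{Outgoing radiation}

\begin{proposition}\label{prop:out}
For every $\eps\in(0,1)$, as $t\to\infty$,
\[
 \int_{r>\eps t}\ea\dd r\to0,\qquad \int_{r>\eps t,\ \abs{r-t}>\eps t}\ee\dd r\to0,\qquad \int_{r>\eps t}\ee\dd r\to\ell.
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:speed}, the energy in $r>(1+\eps)t$ tends to zero. Let $\psi$ be smooth and nondecreasing, with $\psi(0)=0$ and $\psi'\in C_c^\infty(0,\infty)$, and put $h=\psi(r/t)$. For large $t$, \eqref{eq:ida} and \eqref{eq:Pr} give
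\[
 \ddt\int h\ea\dd r\le-\frac1{2t}\int\psi'\Bigl(\frac rt\Bigr)(v_t+v_r)^2\dd r+\frac Ct\int\psi'\Bigl(\frac rt\Bigr)P\dd r.
\]
The last term is integrable in $t$, by \eqref{eq:mor} and \eqref{eq:holder}. Hence $\int h\ea\dd r$ has a limit. Since $\psi$ is arbitrary, we also obtain
\begin{equation}\label{eq:inint}
 \int^\infty\int_{\eps't<r<2t}\ea\dd r\,\frac{\mathrm dt}t<\infty\qquad\text{for every }\eps'>0.
\end{equation}
Thus the limit of $\int h\ea\dd r$ is zero, which proves the first assertion.

Suppose now that $\psi'$ is supported in $(0,1)$. By \eqref{eq:ide},
\[
 \ddt\int h\ee\dd r=\frac1t\int\psi'\Bigl(\frac rt\Bigr)\Bigl[\Bigl(1-\frac rt\Bigr)\ee-\ea\Bigr]\dd r.
\]
The integral $\int h\ee\dd r$ is bounded. By \eqref{eq:inint} it has a limit, and $t^{-1}\int\psi'(r/t)\ee\dd r$ is integrable in $t$. Every $\psi_0\in C_c^\infty(0,1)$ is a difference of two such functions $\psi$, and $\abs{\psi_0}$ is dominated by the derivative of a third. So $\int\psi_0(r/t)\ee\dd r$ has a limit and is integrable against $\mathrm dt/t$. It therefore tends to zero. This proves the second assertion, and the third follows from \eqref{eq:ell}.
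\end{proof}

\subsection{Free radiation}
We use Friedlander's theorem on radiation fields, in the form given in \cite[Theorem~2.1]{DKM19}. For $n\ge3$ and every $G\in L^2(\R)$, there is a radial finite-energy free wave $u_L$ such that, as $t\to\infty$,
\begin{equation}\label{eq:fried}
 r^{\frac{n-1}2}(\partial_tu_L,\partial_ru_L)-\bigl(G(r-t),-G(r-t)\bigr)\to0\quad\text{in }L^2((0,\infty),\mathrm dr).
\end{equation}

\begin{proposition}\label{prop:free}
Under \eqref{eq:short}, there is a finite-energy free wave $u_L$ such that
\[
 \|\nabla_{t,x}(u-u_L)\|_{L^2(r>t/2)}+\|\nabla_{t,x}u_L\|_{L^2(r<t/2)}\to0\qquad\text{as }t\to\infty.
\]
\end{proposition}

\begin{proof}
Put $\kappa=(n-1)(q-1)/2>1$, and fix $1<\kappa'<\min\{\kappa,2\}$. By \eqref{eq:radial} and \eqref{eq:ext}, $u\to0$ as $r\to\infty$, uniformly in $t$. So \eqref{eq:Pr} and $(f_1)$ give $R_2\ge R_0$ such that $rP_r\le-\kappa'P$ for $r\ge R_2$.

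\step{Step 1: the energy stays near the light cone.}
Let $0\le t_1\le t_2$ and $\tau\le t_1-R_2$. Apply \eqref{eq:ida} with $h=\min\{r,\Lambda\}\psi(t-r)$, where $\psi\ge0$ is nonincreasing and vanishes on $[\tau,\infty)$. The integrand is at most $-c\,\psi\,\ea\,\mathbf 1_{\{r<\Lambda\}}$. Letting $\psi\uparrow\mathbf 1_{(-\infty,\tau)}$ and $\Lambda\to\infty$, we obtain
\begin{equation}\label{eq:rp}
 \int_{r>t_2-\tau}r\ea(t_2)\dd r+c\int_{t_1}^{t_2}\int_{r>t-\tau}\ea\dd r\dd t\le\int_{r>t_1-\tau}r\ea(t_1)\dd r.
\end{equation}
For $t_1=0$ and $\tau=-R_2$, the right side is finite, by \eqref{eq:short} and Hardy's inequality $\int u^2r^{-1}\dd x\le C\int ru_r^2\dd x$. Hence $\int_{r>t+R_2}r\ea(t)\dd r$ is bounded. Now take $t_1=3T$ and $\tau=2T$ in \eqref{eq:rp}. By Proposition~\ref{prop:out}, as $T\to\infty$,
\[
 \int_{3T}^\infty\int_{r>t-2T}\ea\dd r\dd t\le C+CT\int_{r>T}\ea(3T)\dd r=o(T).
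\]
Next apply \eqref{eq:ide} with $h=\psi((t-r)/T)$, where $\psi$ decreases from $1$ to $0$ on $[1,2]$. Since $h_t+h_r=0$ and $0\le h_r\le C/T$, we obtain, uniformly for $t\ge3T$,
\[
 \int_{r>t-2T}\ee(t)\dd r\ge\int_{r>2T}\ee(3T)\dd r-o(1)=\ell-o(1).
\]
Together with Proposition~\ref{prop:out} and Lemma~\ref{lem:speed}, this gives
\begin{equation}\label{eq:tight}
 \lim_{T\to\infty}\limsup_{t\to\infty}\int_{r>t/2,\ \abs{r-t}>T}\ee\dd r=0.
\end{equation}

\step{Step 2: convergence along rays.}
Take $h=\psi(t-r)$ in \eqref{eq:ide}, and let $\psi$ tend to the indicator of a half-line. This shows that $\int P\dd r\le C$ along every outgoing ray in $\{t\ge0,\ r\ge R_2\}$. Moreover
\[
 (\partial_t+\partial_r)(v_t-v_r)=-P_v,\qquad
 \abs{P_v}\le Cr^{-1}P^{\frac12}+Cr^{-\frac\kappa{q+1}}P^{\frac q{q+1}}.
\]
By H\"older's inequality, the integral of $\abs{P_v}$ over the part $r\ge\rho$ of a ray is at most $C\rho^{-1/2}+C\rho^{(1-\kappa)/(q+1)}$. Hence $(v_t-v_r)(t,t+\cdot)$ converges in $L^2_{\rm loc}(\R)$ to a function $2G$. By \eqref{eq:tight}, $G\in L^2(\R)$ and
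\[
 (v_t-v_r)(t,r)-2G(r-t)\to0\quad\text{in }L^2((t/2,\infty),\mathrm dr).
\]
In the same norm, $v_t+v_r\to0$ by Proposition~\ref{prop:out}, and $v_r-r^{(n-1)/2}u_r\to0$ by \eqref{eq:holder}. The free wave in \eqref{eq:fried} therefore has the required properties.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
We prove the theorem for every controlled solution, and show at the same time that $N$ is bounded.

Let $t_j\to\infty$. By Theorem~\ref{thm:rigid}, a subsequence of $u(t_j+\cdot,\cdot)$ converges to a time-independent $Q\in\Omega$. By Proposition~\ref{prop:stat}, $Q\in\mathcal S$, $\ell=E-E(Q)$, $N(t_j)$ is bounded, and $u(t_j)\to Q$ in $L^{p+1}$. Since the original sequence was arbitrary, $\sup N<\infty$.

Fix a small $\eps>0$ and a large $R$, and split space into three regions. In $r<2R$, Proposition~\ref{prop:stat} shows that $\nabla_{t,x}(u-Q)(t_j)\to0$ in $L^2$ and $u(t_j)\to Q$ in $L^{q+1}$. In $2R<r<\eps t_j$, the energies of $u(t_j)$ and $Q$ are at most $CR^{-\sigma}+o(1)$, by \eqref{eq:gap} and \eqref{eq:tail}. In $r>\eps t_j$, the energy of $Q$ tends to zero and Proposition~\ref{prop:out} applies to $u$. Letting $j\to\infty$ and then $R\to\infty$ proves (i)--(iii) along the subsequence.

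If $\mathcal S$ is countable, then $\Omega\subset\mathcal S$ is a countable connected metric space, and hence a single point $Q$. So (i)--(iii) hold as $t\to\infty$. Under \eqref{eq:short}, statement (iv) follows from (ii) in $r<t/2$ and from Proposition~\ref{prop:free}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:control}, $u$ is controlled, so the preceding proof applies. Let $Q\in\mathcal S\setminus\{0\}$. For large $r$ we have $\abs Q<1$, and hence $Qf(Q)\le0$. By the maximum principle and uniqueness for the radial equation, $Q$ has no zeros there. Its remaining zeros are simple, so they are finite in number. Theorem~A now gives $Q=\pm u_k$ for some $k\ge0$. Thus $\mathcal S\subset\{0\}\cup\{\pm u_k:k\ge0\}$ is countable, and the theorem follows.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BL} H. Berestycki and P.-L. Lions, \emph{Nonlinear scalar field equations, I and II}, Arch. Rational Mech. Anal. 82 (1983), 313--345 and 347--375.
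\bibitem{BRS} N. Burq, G. Raugel and W. Schlag, \emph{Long time dynamics for damped Klein--Gordon equations}, Ann. Sci. \'Ec. Norm. Sup\'er. 50 (2017), 1447--1498.
\bibitem{Cazenave} T. Cazenave, \emph{Uniform estimates for solutions of nonlinear Klein--Gordon equations}, J. Funct. Anal. 60 (1985), 36--55.
\bibitem{CW} W. Chen and Z. Wang, \emph{Uniqueness of prescribed-node radial bound states for a zero-mass double-power equation}, arXiv:2610.15405.
\bibitem{CHS} X. Chen, J. Holmer and S. Shen, \emph{A counterexample to fixed-profile soliton resolution for the three-dimensional quintic wave equation}, arXiv:2611.17291.
\bibitem{ChengWang} Z. Cheng and S. Wang, \emph{Uniqueness and radial nondegeneracy of nodal states for a mixed-power scalar field equation}, arXiv:2610.38347.
\bibitem{CLS} A. Cohen, Z. Li and W. Schlag, \emph{Uniqueness of excited states to $-\Delta u+u-u^3=0$ in three dimensions}, Anal. PDE 17 (2024), 1887--1906.
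\bibitem{CDKM} C. Collot, T. Duyckaerts, C. Kenig and F. Merle, \emph{Soliton resolution for the radial quadratic wave equation in six space dimensions}, arXiv:2201.01848.
\bibitem{CGY} C. Cort\'azar, M. Garc\'ia-Huidobro and C. Yarur, \emph{On the uniqueness of sign changing bound state solutions of a semilinear equation}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 28 (2011), 599--621.
\bibitem{DR} M. Dafermos and I. Rodnianski, \emph{A new physical-space approach to decay for the wave equation with applications to black hole spacetimes}, XVIth International Congress on Mathematical Physics, World Scientific, 2010, 421--432.
\bibitem{DKMM} T. Duyckaerts, C. Kenig, Y. Martel and F. Merle, \emph{Soliton resolution for critical co-rotational wave maps and radial cubic wave equation}, arXiv:2103.01293.
\bibitem{DKM13} T. Duyckaerts, C. Kenig and F. Merle, \emph{Classification of radial solutions of the focusing, energy-critical wave equation}, Camb. J. Math. 1 (2013), 75--144.
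\bibitem{DKM19} T. Duyckaerts, C. Kenig and F. Merle, \emph{Scattering profile for global solutions of the energy-critical wave equation}, J. Eur. Math. Soc. 21 (2019), 2117--2162; arXiv:1601.02107.
\bibitem{DKM23} T. Duyckaerts, C. Kenig and F. Merle, \emph{Soliton resolution for the radial critical wave equation in all odd space dimensions}, Acta Math. 230 (2023), 1--92.
\bibitem{DY} T. Duyckaerts and J. Yang, \emph{Scattering to a stationary solution for the superquintic radial wave equation outside an obstacle}, Ann. Inst. Fourier 71 (2021), 1845--1884.
\bibitem{GV} J. Ginibre and G. Velo, \emph{The global Cauchy problem for the non linear Klein--Gordon equation}, Math. Z. 189 (1985), 487--505; Part II, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 6 (1989), 15--35.
\bibitem{Glassey} R. Glassey, \emph{On the asymptotic behavior of nonlinear wave equations}, Trans. Amer. Math. Soc. 182 (1973), 187--200.
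\bibitem{GJL} Y. Guo, W. Ji and Y. Luo, \emph{Uniqueness of bound states for double-power scalar field equations}, arXiv:2610.15232.
\bibitem{JL} J. Jendrej and A. Lawrie, \emph{Soliton resolution for the energy-critical nonlinear wave equation in the radial case}, Ann. PDE 9 (2023); arXiv:2203.09614.
\bibitem{JLX} H. Jia, B. Liu and G. Xu, \emph{Long time dynamics of defocusing energy critical $3+1$ dimensional wave equation with potential in the radial case}, Comm. Math. Phys. 339 (2015), 353--384.
\bibitem{Kato} T. Kato, \emph{Growth properties of solutions of the reduced wave equation with a variable coefficient}, Comm. Pure Appl. Math. 12 (1959), 403--425.
\bibitem{Komech} A. Komech, \emph{Attractors of Hamilton nonlinear PDEs}, Discrete Contin. Dyn. Syst. 36 (2016), 6201--6256.
\bibitem{Kwong} M. K. Kwong, \emph{Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$}, Arch. Rational Mech. Anal. 105 (1989), 243--266.
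\bibitem{Levine} H. Levine, \emph{Instability and nonexistence of global solutions to nonlinear wave equations of the form $Pu_{tt}=-Au+\mathcal F(u)$}, Trans. Amer. Math. Soc. 192 (1974), 1--21.
\bibitem{Morawetz} C. Morawetz, \emph{Time decay for the nonlinear Klein--Gordon equation}, Proc. Roy. Soc. London Ser. A 306 (1968), 291--296.
\bibitem{ST} J. Serrin and M. Tang, \emph{Uniqueness of ground states for quasilinear elliptic equations}, Indiana Univ. Math. J. 49 (2000), 897--923.
\bibitem{Shen1} R. Shen, \emph{Energy distribution of radial solutions to energy subcritical wave equation with an application on scattering theory}, arXiv:1808.08656.
\bibitem{Shen2} R. Shen, \emph{Scattering of solutions to NLW by inward energy decay}, arXiv:1909.01881.
\bibitem{Tang} M. Tang, \emph{Uniqueness of bound states to $\Delta u-u+\abs u^{p-1}u=0$ in $\R^n$, $n\ge3$}, arXiv:2409.06915.
\bibitem{Veron} L. V\'eron, \emph{Comportement asymptotique des solutions d'\'equations elliptiques semi-lin\'eaires dans $\R^N$}, Ann. Mat. Pura Appl. 127 (1981), 25--50.
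\end{thebibliography}

\end{document}
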